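\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Ped}{\mathrm{Ped}}
\newcommand{\her}{\mathrm{her}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\e}{\varepsilon}
\newcommand{\dl}{\delta}
\newcommand{\Cs}{$\mathrm C^*$}
\newcommand{\demph}{\textbf}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{AF embeddings of non-simple $\mathrm C^*$-algebras}
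\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L05 (46L35, 46L55, 46L80, 19K35)}

\begin{document}

\begin{abstract}
We show that a separable nuclear \Cs-algebra whose stably finite quotients satisfy the universal coefficient theorem (UCT) embeds into an AF algebra if and only if it is stably finite. A separable exact \Cs-algebra whose stably finite subquotients satisfy the UCT does so if and only if it is quasidiagonal. Nothing is assumed about traces or about the ideal lattice. Up to the UCT, this solves the AF embedding problem of Blackadar and Kirchberg.

The solution is unconditional for type I algebras, for crossed products of locally compact metrizable spaces by countable amenable groups, and for higher-rank graph algebras. In particular, an action of $\Z^2$ on the Cantor set has an AF embeddable crossed product exactly when no nonzero nonnegative integer-valued function is a coboundary.
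\end{abstract}

\maketitle

\section{Introduction}

The regularity theory of simple nuclear \Cs-algebras has reached an essentially final form (see \cite{EHSSTW}). Its extension to algebras with ideals was begun by Robert and Tikuisis \cite{RT}, who related nuclear dimension, $\mathcal Z$-stability and Cuntz comparison under finiteness hypotheses on subquotients. A proof of their conjecture on nuclear dimension and $\mathcal Z$-stability has recently been announced \cite{OAI}. Finiteness itself remains much less well understood in the presence of ideals. The strongest thing one can hope for is that it is always explained by an embedding into an AF algebra. Two problems, which go back to Blackadar and Kirchberg \cite{BK}, make this precise:
\begin{enumerate}
\item[(P1)] Does every separable, exact, quasidiagonal \Cs-algebra embed into an AF algebra?
\item[(P2)] Does every separable, nuclear, stably finite \Cs-algebra embed into an AF algebra?
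\end{enumerate}

Positive answers were given by Pimsner for $C(X)\rtimes\Z$ \cite{Pimsner}, by Brown for crossed products of AF algebras by $\Z$ \cite{Brown}, by Spielberg for type I algebras all of whose quotients are stably finite \cite{Spielberg}, and by Ozawa for cones \cite{Ozawa}. The two most general results concern opposite extremes. Gabe settled the traceless case \cite{GabeAF}. Schafhauser, following the quasidiagonality theorem of Tikuisis, White and Winter \cite{TWW}, settled the case of a faithful amenable tracial state, assuming the UCT \cite{Schafhauser}. Between these extremes, the recent survey \cite{Survey} records the problem as open even for type I algebras, and even for $C(X)\rtimes\Z^2$ with $X$ the Cantor set (see also \cite[Problem XI]{STW}).

Here we solve both problems under a UCT hypothesis alone. A subquotient is an ideal of a quotient.

\begin{theorem}\label{thm:nuclear}
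Let $A$ be a separable nuclear \Cs-algebra whose stably finite quotients satisfy the UCT. Then $A$ embeds into an AF algebra if and only if it is stably finite.
\end{theorem}

\begin{theorem}\label{thm:exact}
Let $A$ be a separable exact \Cs-algebra whose stably finite subquotients satisfy the UCT. Then $A$ embeds into an AF algebra if and only if it is quasidiagonal.
\end{theorem}

No separable nuclear \Cs-algebra is known to violate the hypothesis of Theorem \ref{thm:nuclear}, and a counterexample to (P2) would now produce a counterexample to the UCT. In the classical test cases the hypothesis can be verified or circumvented.

\begin{corollary}\label{cor:intro}
Stable finiteness is equivalent to AF embeddability for
\begin{enumerate}[(i)]
\item separable type I \Cs-algebras;
\item crossed products $C_0(X)\rtimes G$, where $X$ is second countable, locally compact and Hausdorff, and $G$ is countable and amenable;
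\item \Cs-algebras of row-finite $k$-graphs without sources.
\end{enumerate}
\end{corollary}

For actions of $\Z^2$ on AF algebras, and thus on the Cantor set, Theorem \ref{thm:Z2} gives a criterion in terms of the action on $K_0$, of the same form as Brown's criterion for $\Z$.

A stably finite algebra may have purely infinite quotients, and its traces may live only on ideals. The subquotients carrying these traces can be ordered like the rationals, which rules out an induction along a composition series. We treat all of them at once. First we find a countable chain of ideals, each carrying a trace that vanishes on the range of the index map (Theorem \ref{thm:filtration}). Each trace gives a Cuntz pair $(\pi_y,\sigma_y)$ of representations of the whole algebra, and we arrange that $\pi_y-\sigma_y$ tends to zero in norm (Theorem \ref{thm:pairs}). Finally we add up the pairs over an AF algebra in which every level of the chain is infinitesimal relative to the higher ones. There $\bigoplus\sigma_y$ can be subtracted from $\bigoplus\pi_y$, and what remains is an embedding (Theorem \ref{thm:criterion}). This last step needs neither traces nor the UCT.

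Several ingredients have a history. The role of the index map comes from Spielberg \cite{Spielberg} and Brown--Dadarlat \cite{BD}. That finiteness should be tested on compact ideals is visible in \cite[Sections 3 and 7]{RT} and in \cite{GabeAF}. Totally ordered ideal lattices were used for AF embeddings by R\o rdam \cite{RordamAH} and Gabe \cite{GabeAF}. Our use of a quasicentral approximate unit in Lemma \ref{lem:isometry} descends from Voiculescu \cite{Voiculescu}. Combining stable uniqueness with the UCT in a sequence algebra is a method of Lin \cite{Lin} and Dadarlat--Eilers \cite{DE}, which Dadarlat applied to AF embeddings \cite{DadarlatTop}. Schafhauser's theorem is an input to our proof.

We do not remove the UCT, which enters only in Section \ref{sec:pairs}. The following case of (P1) is therefore left open.

\begin{question}
Does every simple, separable, nuclear, quasidiagonal \Cs-algebra embed into an AF algebra?
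\end{question}

Section \ref{sec:prelim} collects the results that we quote. Section \ref{sec:filtration} constructs the chain of ideals. Section \ref{sec:criterion} proves the embedding criterion, and Section \ref{sec:pairs} produces Cuntz pairs that satisfy it. The main theorems and their applications are deduced in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

Ideals are closed and two-sided. We write $A^\sim$ for $A$ with a new unit adjoined, $\Ped(A)$ for the Pedersen ideal, and $\her(a)$ for $\overline{aAa}$. The universal UHF algebra is $\QQ$, with trace $\tr$. For a Hilbert module $E$, the adjointable and compact operators are $\LL(E)$ and $\K(E)$, and $H_C=\ell^2\otimes C$. Representations of $A$ on Hilbert modules may be degenerate. They are always extended unitally to $A^\sim$.

\subsection{Finiteness and traces}
We call $A$ \demph{stably finite} if every isometry in every $M_n(A^\sim)$ is unitary. Equivalently, no nonzero projection in $A\otimes\K$ has class zero in $K_0(A)$. This property passes to subalgebras, products, inductive limits and tensor products with AF algebras. AF embeddability implies quasidiagonality, which implies stable finiteness \cite[Chapter 7]{BO}.

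Unless we say otherwise, a \demph{trace} is lower semicontinuous and densely finite, and it may be zero. Traces on $I$ correspond to positive tracial functionals on $\Ped(I)$ \cite[5.6.7]{Pedersen}, and we topologize them by pointwise convergence there. The \demph{kernel} of $\tau$ is the ideal $\{x\mid\tau(x^*x)=0\}$. A trace induces $\tau_*\colon K_0(I)\to\R$, with $\tau_*([p]-[q])=\tau(p-q)$ when $p-q\in M_n(\Ped(I))$. We call $\tau$ \demph{amenable} if $\pi_\tau(I)''$ is injective. This is automatic if $I$ is nuclear, and for tracial states it implies amenability in the usual sense.

An ideal $I$ is \demph{compact} if it is not the closure of a directed union of strictly smaller ideals. In that case $\Ped(I)_+$ contains a full element $e$, and the traces with $\tau(e)=1$ form a compact convex base, possibly empty, of the cone of traces.

Write $\precsim$ for Cuntz subequivalence and $d_\tau(a)=\lim_n\tau(a^{1/n})$. Suppose that $I$ is exact, $I\cong I\otimes\QQ$, $a,b\in(I\otimes\K)_+$ and $0<\gamma<1$. Then
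\begin{equation}\label{eq:comparison}
d_\tau(a)\leq\gamma\, d_\tau(b)\text{ for all }\tau\quad\Longrightarrow\quad a\precsim b,
\end{equation}
where $\tau$ ranges over all lower semicontinuous traces, densely finite or not. See \cite{RordamZ}, \cite[Propositions 4.2 and 6.2]{ERS} and \cite[Remark 2.29]{BlKi}.

\begin{theorem}[{Schafhauser \cite[Theorem A]{Schafhauser}}]\label{thm:sch}
A separable, unital, exact \Cs-algebra which satisfies the UCT and has a faithful amenable tracial state admits a trace-preserving embedding into a simple unital AF algebra with a unique tracial state.
\end{theorem}

\subsection{Nuclear maps}\label{sec:nuclear}
Let $A$ be separable and exact. We use three facts about completely positive (c.p.)\ maps out of $A$; see \cite[Proposition 3.3]{DadarlatQD} and \cite[Proposition 3.2]{GabeLift}. A bounded family of nuclear maps defines a nuclear map into the product. A nuclear $*$-homomorphism vanishing on an ideal $I$ induces a nuclear map on $A/I$. Every representation $A\to\LL(H_C)$, with $C$ separable and nuclear, is nuclear.

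A convex cone of c.p.\ maps $A\to E$ is \demph{operator convex} if, along with $\phi$, it contains the maps $a\mapsto\sum_{i,j}d_i^*\phi(c_i^*ac_j)d_j$ for all finite families $c_i\in A$, $d_i\in E$. The next result is a form of Kirchberg's Hahn--Banach argument.

\begin{theorem}[{\cite[Theorem 2.5]{GabeLift}; cf.\ \cite{KR05}}]\label{thm:HB}
Let $A$ be exact, and let $\mathcal C$ be a point-norm closed operator convex cone of nuclear maps $A\to E$. Let $\rho\colon A\to E$ be a nuclear c.p.\ map. If, for every $a\in A_+$, the element $\rho(a)$ lies in the ideal generated by $\{\phi(a)\mid\phi\in\mathcal C\}$, then $\rho\in\mathcal C$.
\end{theorem}

\subsection{Cuntz pairs and stable uniqueness}\label{sec:stable}
A \demph{Cuntz pair} consists of two representations $\pi,\sigma$ of $A$ on a Hilbert $C$-module with $\pi(a)-\sigma(a)$ compact for all $a$. Cuntz pairs on $H_C$ represent all elements of $KK(A,C)$. If $A$ satisfies the UCT, $K_0(C)$ is divisible and $K_1(C)=0$, then \cite{RS}
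\begin{equation}\label{eq:UCT}
KK^i(A,C)\cong\mathrm{Hom}(K_i(A),K_0(C)),\qquad i=0,1.
\end{equation}

A \demph{test set} is a finite set $F$ of unitaries in $A^\sim$ with $1\in F=F^*$. Let $\alpha,\alpha'$ be unital c.p.\ (u.c.p.)\ maps from $A^\sim$ to $\LL(E)$ and $\LL(E')$. An \demph{$(F,\eta)$-equivalence} from $\alpha$ to $\alpha'$ is a unitary $U\colon E\to E'$ with $\|U\alpha(a)-\alpha'(a)U\|\leq\eta$ for $a\in F$. A representation of $A$ on a separable Hilbert space is \demph{ample} if it has infinite multiplicity and is faithful on $A^\sim$.

\begin{theorem}[Dadarlat--Eilers]\label{thm:DE}
Let $A$ and $J$ be separable, with $A$ satisfying the UCT. Let $\pi,\sigma\colon A\to M(J)$ be nuclear representations forming a Cuntz pair with class zero in $KK(A,J)$. Let $\omega$ be an ample representation of $A$ on $\ell^2$. Then for every test set $F$ and $\eta>0$ there is an $(F,\eta)$-equivalence from $\pi\oplus(\omega\otimes1)$ to $\sigma\oplus(\omega\otimes1)$ which lies in $1+\K(J\oplus H_J)$.
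\end{theorem}

Indeed, $KK_{\mathrm{nuc}}(A,J)=KK(A,J)$ by \cite{Skandalis}, so \cite[Theorem 3.10]{DE} gives the statement with some weakly nuclear representation in place of $\omega\otimes1$. That representation is absorbed by $\omega\otimes1$, by Kasparov's form of Voiculescu's theorem \cite{Kasparov}, \cite[Section 2]{DE}. See also \cite{Szabo}.

We shall need to replace the added summand by another one. Suppose that $U\colon E\oplus G\to E'\oplus G$ is a unitary, that $U-(T\oplus1)$ is compact for some $T$, and that projections $q_k$ on $G$ converge strictly to $1$. Compress $U-(T\oplus1)$ by $1\oplus q_k$, add $T\oplus1$ back, and take the polar part. This shows that $U$ has arbitrarily small compact perturbations which are unitary and equal to the identity on some $(1-q_k)G$. To such unitaries the following applies.

\begin{lemma}\label{lem:exchange}
Let $F$ be a test set and $0<\dl\leq1$. Let $\alpha,\alpha',\chi$ be u.c.p.\ maps on $A^\sim$, acting on modules $E,E',G'$, and let $\sigma$ be a representation on $G$. Let $q\leq q'$ be projections on $G$, and let $W\in\LL(G,G')$ satisfy $W^*W=q'$ and
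\[
\|(1-q')\sigma(a)q\|\leq\dl,\qquad\|W^*\chi(a)W-q'\sigma(a)q'\|\leq\dl\qquad(a\in F).
\]
If $U$ is an $(F,\eta)$-equivalence from $\alpha\oplus\sigma$ to $\alpha'\oplus\sigma$ which is the identity on $(1-q)G$, then
\[
U':=(0\oplus1)+(1\oplus W)\big(U-(0\oplus1)\big)(1\oplus W)^*
\]
is an $(F,\eta+8\sqrt\dl)$-equivalence from $\alpha\oplus\chi$ to $\alpha'\oplus\chi$.
\end{lemma}

\begin{proof}
The operator $U'$ is a copy of $U$ on $E\oplus WqG$ and the identity on the complement, so it is unitary. For $a\in F$ put $X=\chi(a)Wq$ and $Y=W\sigma(a)q$. Since $\sigma(a)$ is unitary, $\|Y^*X-q\|\leq\dl+\dl^2$. From $(X-Y)^*(X-Y)\leq2q-Y^*X-X^*Y$ we get
\begin{equation}\label{eq:exchange}
\|\chi(a)Wq-W\sigma(a)q\|\leq2\sqrt\dl.
\end{equation}
Set $Z=U-(0\oplus1)$ and $\hat W=1\oplus W$. Then $\|Z\|\leq2$, $Z=(1\oplus q)Z(1\oplus q)$, and $Z$ intertwines $\alpha\oplus\sigma$ with $\alpha'\oplus\sigma$ up to $\eta$ on $F$. By \eqref{eq:exchange} for $a$ and for $a^*$,
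\begin{align*}
\|(\alpha'\oplus\chi)(a)\hat WZ\hat W^*-\hat W(\alpha'\oplus\sigma)(a)Z\hat W^*\|&\leq4\sqrt\dl,\\
\|\hat WZ\hat W^*(\alpha\oplus\chi)(a)-\hat WZ(\alpha\oplus\sigma)(a)\hat W^*\|&\leq4\sqrt\dl.
\end{align*}
The summand $0\oplus1$ of $U'$ intertwines exactly, and the result follows.
\end{proof}

\section{Filtrations by traces}\label{sec:filtration}

Call an ideal $I$ of $A$ \demph{admissible} if $A/I$ is stably finite; this includes $I=A$. Intersections of admissible ideals are admissible, and so are closures of increasing unions. Call a trace $\tau$ on an ideal $I$ \demph{balanced} if $\tau_*$ vanishes on the kernel of $K_0(I)\to K_0(A)$, that is, on the range of the index map $\partial\colon K_1(A/I)\to K_0(I)$. This condition is closed, and it passes to restrictions to smaller ideals.

A \demph{tracial filtration} of $A$ is a family $(I_y,\tau_y)_{y\in\Lambda}$ indexed by a countable totally ordered set. Here $I_y$ is an admissible ideal, $\tau_y$ is a balanced trace on $I_y$ with kernel $N_y$, and we require:
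\begin{enumerate}
\item[(F1)] $I_x\subseteq N_y$ whenever $x<y$;
\item[(F2)] for every nonzero $a\in A_+$ and $\e>0$ there is $y$ with $(a-\e)_+\in I_y$ and $a\notin N_y$.
\end{enumerate}
The case $\tau_y=0$, $N_y=I_y$ is allowed. The goal of this section is:

\begin{theorem}\label{thm:filtration}
Let $A$ be a separable exact \Cs-algebra.
\begin{enumerate}[(i)]
\item If $A$ is stably finite and $A\cong A\otimes\QQ$, then $A$ has a tracial filtration.
\item If $A$ is quasidiagonal, then $A$ has a tracial filtration whose traces are amenable.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:defect}
Let $\tau$ be a balanced trace on $I$, with kernel $N$. If $v\in M_n((A/N)^\sim)$ is an isometry and $1-vv^*\in M_n(I/N)$, then $v$ is unitary. In particular, if $I$ is admissible then so is $N$.
\end{lemma}

\begin{proof}
Modulo $I$, the element $v$ is a unitary $u$. Naturality of the index map gives $\tau(1-vv^*)=-\tau_*(\partial[u])=0$, and $\tau$ is faithful on $I/N$.
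\end{proof}

\begin{lemma}\label{lem:compact}
Let $A$ be as in Theorem \ref{thm:filtration} (i). Every nonzero compact ideal $L$ of $A$ carries a nonzero balanced trace.
\end{lemma}

\begin{proof}
Suppose not, and let $\Delta$ be a compact base for the traces on $L$. By compactness, finitely many elements of $\ker(K_0(L)\to K_0(A))$ have no common zero on $\Delta$. They map $\Delta$ onto a compact convex subset of some $\R^r$ which misses $0$. Separating by a rational functional, we find $x$ in this kernel with $\tau_*(x)\geq1$ for all $\tau\in\Delta$. (If $\Delta$ is empty, take $x=0$.)

Let $c\in L$ be strictly positive. Write $x=[p]-[q]$, where $p\in M_n(L^\sim)$ and $q\in M_n(\C)$ are projections. After perturbing $p$, we have $p-q\in M_n(\her((c-t)_+))$ for some $t>0$ such that $(c-t)_+$ is full in $L$. Add the same nonzero identity matrix to $p$ and $q$, large enough that they become equivalent in $M_n(A^\sim)$.

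Choose continuous functions $0\leq f_j\leq1$, for $j\in\N$, which are $0$ on $[0,t/2]$ and $1$ on $[t,\infty)$, and satisfy $f_{j+1}f_j=f_j$. Put $e_j=f_j(c)\otimes1_n$. Each $e_j$ commutes with $q$ and is a unit for $p-q$. So it commutes with $p$, and
\[
p(1-e_j)=q(1-e_j),\qquad d_\tau(pe_j)=d_\tau(qe_j)+\tau_*(x)\quad(\tau\in\Delta).
\]
The $e_j$ have a common bound in $M_n(\Ped(L))$, so there is $M\geq1$ with $d_\tau(e_j)\leq M$ for all $j$ and all $\tau\in\Delta$. Fix $k\geq2M+1$ and set
\[
X=e_1\oplus\bigoplus_{j=1}^kqe_{j+1},\qquad Y=\bigoplus_{j=1}^kpe_j.
\]
For $\tau\in\Delta$, telescoping gives $d_\tau(Y)-d_\tau(X)\geq k-2M\geq1$, while $d_\tau(Y)\leq kM$. A lower semicontinuous trace on $L$ which is not densely finite has $d_\tau(Y)=\infty$, because $Y$ is full. So \eqref{eq:comparison} applies with $\gamma=1-\frac1{kM}$, and $X\precsim Y$. Since $pe_j$ and $p(1-e_{j+1})$ are orthogonal, in the Cuntz semigroup of $A^\sim$ we obtain
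\[
k[q]+[e_1]\leq[X]+\sum_{j=1}^k[q(1-e_{j+1})]\leq\sum_{j=1}^k\big([pe_j]+[p(1-e_{j+1})]\big)\leq k[p]=k[q].
\]
As $e_1\neq0$, the projection $q\otimes1_k$ is infinite \cite[Lemma 3.1]{KR00}. This contradicts stable finiteness.
\end{proof}

A compact ideal need not be admissible, so we have to extend these traces.

\begin{lemma}\label{lem:hull}
Let $A$ be as in Theorem \ref{thm:filtration} (i), let $a\in A_+$ be nonzero, and let $\e>0$. Let $I$ be the smallest admissible ideal containing $(a-\e)_+$. If $a\in I$, then $I$ carries a balanced trace $\tau$ with $\tau(a)>0$.
\end{lemma}

\begin{proof}
Put $h=(a-\e)_+$. The zero ideal is admissible and $I\neq0$, so $h\neq0$. Let $\mathcal S$ be the set of ideals $L$ that end a finite chain $L_0\subseteq\dots\subseteq L_r=L$ of the following kind: $L_0$ is generated by $h$, and $L_{j+1}/L_j$ is generated by the entries of $1-v_jv_j^*$, for an isometry $v_j$ in a matrix algebra over $(A/L_j)^\sim$.

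Every member of $\mathcal S$ lies in $I$. The set $\mathcal S$ is closed under sums, since the steps of one chain can be repeated at the end of another. Let $L_\infty$ be the closure of its union. An isometry over $(A/L_\infty)^\sim$ is close to the image of an isometry over $(A/L)^\sim$ for some $L\in\mathcal S$, and that image is unitary. Hence $L_\infty$ is admissible, and $L_\infty=I$.

The union of $\mathcal S$ therefore contains $\Ped(I)$, and so it contains $(a-\e/2)_+$. Let $\mathcal S'$ be the cofinal set of those $L\in\mathcal S$ which contain this element, and fix $L\in\mathcal S'$. Then $h\in\Ped(L)$. If a directed family of ideals has dense union in $L$, its members eventually contain $h$, hence $L_0$. If they eventually contain $L_j$, then modulo $L_j$ they eventually contain the entries of the projection $1-v_jv_j^*$, and so they contain $L_{j+1}$. Thus $L$ is compact.

If a balanced trace on $L$ vanishes at $h$, then its kernel contains $L_0,L_1,\dots,L_r$ in turn, by Lemma \ref{lem:defect}. So every nonzero balanced trace on $L$ is positive at $h$. With Lemma \ref{lem:compact}, this shows that the balanced traces on $L$ with $\tau(h)=1$ form a nonempty compact space. The inverse limit of these spaces over $\mathcal S'$ is nonempty. A point of it is a trace $\tau$ on $\bigcup_{L\in\mathcal S'}\Ped(L)=\Ped(I)$ with $\tau(a)\geq1$. It is balanced because $K_0(I)=\varinjlim K_0(L)$.
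\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:filtration}]
It is enough to obtain (F2) for the countably many pairs $((c-s)_+,s)$, where $c$ runs through a countable dense subset of $A_+$ and $s\in(0,\|c\|)$ is rational. Indeed, if $3s<\min(\e,\|a\|)$ and $\|a-c\|<s$, then $(a-\e)_+\precsim(c-2s)_+$ and $0\neq(c-s)_+\precsim a$.

(i): We treat these pairs one at a time, keeping a finite chain that satisfies (F1). Let $(a,\e)$ be the next pair. If $a\in I_y\setminus N_y$ for some $y$ already present, there is nothing to do. Otherwise the chain splits into an initial segment on which $a\notin I_y$ and a final segment on which $a\in N_y$. Let $J$ be the largest $I_y$ in the first, or $0$ if it is empty. Let $J'$ be the smallest $N_y$ in the second, or $A$ if it is empty. Then $J\subseteq J'$ and $a\in J'\setminus J$. Both ideals are admissible, by Lemma \ref{lem:defect}.

Let $I$ be the smallest admissible ideal containing $J$ and $(a-\e)_+$. Then $I\subseteq J'$. If $a\notin I$, put $\tau=0$. If $a\in I$, apply Lemma \ref{lem:hull} in $A/J$ and pull the trace back to $I$. This gives a balanced trace $\tau$ whose kernel contains $J$ but not $a$. In either case, insert $(I,\tau)$ between the two segments. Then (F1) persists, and (F2) holds for $(a,\e)$. The union of the finite chains is a tracial filtration.

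(ii): Quasidiagonality gives an embedding of $A$ into a norm ultraproduct $M=\prod_{\mathcal U}M_{k_n}(\C)$ with a c.p.\ lift. The embedding is nuclear, by Section \ref{sec:nuclear}. For a nonzero projection $p=(p_n)$ in $M$, let $M_p$ be the ideal it generates, and set
\[
\tau_p(x)=\sup_{t>0}\lim_{\mathcal U}\frac{\mathrm{Tr}((x_n-t)_+)}{\mathrm{Tr}(p_n)}\qquad(x=(x_n)\in M_+).
\]
This restricts to a trace on $M_p$, and so on $I_p=A\cap M_p$.

The ideal $I_p$ is admissible, because $M/M_p$ has stable rank one. Since $M$ has real rank zero, elements of $K_0(M_p)$ are differences of classes of projections. If such a difference vanishes in $K_0(M)$, then the two projections have the same ranks along $\mathcal U$. So $\tau_p$ is balanced on $M_p$, and hence on $I_p$. The weak closure $\mathcal N$ of $\pi_{\tau_p}(I_p)$ is the GNS algebra of $\tau_p|_{I_p}$. The trace is semifinite on $\mathcal N$, so there is a conditional expectation of $\pi_{\tau_p}(M_p)''$ onto it. Thus $I_p\to\mathcal N$ is nuclear with weakly dense range, and $\mathcal N$ is injective \cite[Sections 3.6 and 3.8]{BO}.

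For each of our pairs $(a,\e)$, choose a positive lift $(a_n)$ of $a$ and $0<t<\min(\e,\|a\|)$. Let $p_n$ be the spectral projection of $a_n$ for $(t,\infty)$. Then $p\neq0$, $(a-\e)_+\in I_p$ and $\tau_p(a)\geq t$, which gives (F2). For two such projections $p,p'$, consider $\lim_{\mathcal U}\mathrm{Tr}(p_n)/\mathrm{Tr}(p'_n)$. If it lies in $(0,\infty)$, the ideals agree and the traces are proportional, and we keep only one of them. Declare $p<p'$ if it is $0$. In that case $M_p\subseteq M_{p'}$ and $\tau_{p'}$ vanishes on $M_p$, which is (F1).
\end{proof}

\section{An embedding criterion}\label{sec:criterion}

In what follows, $y\to\infty$ means that $y$ leaves every finite subset of $\Lambda$. It does not refer to the order.

\begin{theorem}\label{thm:criterion}
Let $A$ be a separable exact \Cs-algebra, $C$ a simple unital AF algebra, and $\Lambda$ a countable totally ordered set. Let $(\pi_y,\sigma_y)_{y\in\Lambda}$ be Cuntz pairs of representations of $A$ on $H_C$ such that
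\begin{enumerate}[(i)]
\item $\|\pi_y(a)-\sigma_y(a)\|\to0$ as $y\to\infty$, for every $a\in A$;
\item for every nonzero $a\in A_+$ and $\e>0$ there is $y$ such that $\pi_y(a)\neq0$ and $\sigma_x((a-\e)_+)=0$ for all $x\geq y$.
\end{enumerate}
Then $A$ embeds into an AF algebra.
\end{theorem}

We fix these data for the rest of the section. Adjoin a largest element $\top$ to $\Lambda$. Order the free abelian group on $\Lambda\cup\{\top\}$ by the sign of the coefficient of the largest index that occurs. A countable totally ordered abelian group is a dimension group, so this is $K_0(B_0)$ for a unital AF algebra $B_0$ with $[1]=\top$. Choose projections $p_y\in B_0$ of class $y$, with $p_\top=1$. Then
\begin{equation}\label{eq:infinitesimal}
p_{x_1}\oplus\dots\oplus p_{x_r}\precsim p_y\qquad\text{whenever }x_1,\dots,x_r<y.
\end{equation}

Define Hilbert $B_0\otimes C$-modules, and representations of $A$ on them, by
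\begin{align*}
G_1&=\bigoplus_{y\in\Lambda}p_yB_0\otimes H_C,&\sigma&=\bigoplus_{y\in\Lambda}1\otimes\sigma_y,\\
H_1&=(B_0\otimes C)\oplus G_1,&\pi&=0\oplus\bigoplus_{y\in\Lambda}1\otimes\pi_y.
\end{align*}
Both modules are direct sums of modules $p_yB_0\otimes C$, and we call $y$ the \demph{level} of such a summand. A \demph{coordinate projection} is the projection onto finitely many summands. Coordinate projections form an approximate unit for the compact operators.

Put $G=G_1\otimes\QQ$ and $H=H_1\otimes\QQ$, and keep the same names for operators tensored with $1_\QQ$. Left multiplication by $\QQ$ commutes with all such operators. The algebra $\K(H)$ is AF. If $\iota\colon G\to H$ is the inclusion, then $\pi(a)\iota-\iota\sigma(a)$ is compact, by (i). By (ii), $\pi$ is faithful.

The first lemma says that one finite piece of $\pi$ dominates all finite pieces of $\sigma$.

\begin{lemma}\label{lem:domination}
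Let $F$ be a test set and $\dl>0$. Every sufficiently large coordinate projection $r$ on $H$ has the following property. For each coordinate projection $q$ on $G$ and each projection $f\in\QQ$ of trace $\frac12$, there is $W\in\LL(G,H)$ with
\[
W^*W=q,\qquad W=frW,\qquad\|W^*\pi(a)W-q\sigma(a)q\|\leq\dl\quad(a\in F).
\]
\end{lemma}

\begin{proof}
Let $\sigma^\infty$ be the infinite repeat of $\sigma$ on $G_1^\infty$, and let $q_k$ be coordinate projections on $G_1^\infty$ increasing to $1$. Put $E=\ell^\infty(\N,\K(H_1\oplus G_1^\infty))$ and define
\[
\rho\colon A^\sim\to E,\qquad\rho(a)=(q_k\sigma^\infty(a)q_k)_k.
\]
Let $R$ be the closed right ideal of $E$ generated by the constant sequences in $\K(H_1)$. It is invariant under left multiplication by $\pi(A^\sim)$. Hence the closure $\mathcal C$ of the set of finite sums of maps $w^*\pi(\cdot)w$, with $w\in R$, is an operator convex cone. Its members and $\rho$ are nuclear, by Section \ref{sec:nuclear}.

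We check the hypothesis of Theorem \ref{thm:HB}. Let $a\in A^\sim$ be positive and nonzero, and let $E_a$ be the ideal generated by $\{\phi(a)\mid\phi\in\mathcal C\}$. Suppose first that $a\in A$. Given $\e>0$, take $y$ as in (ii). Since $\pi_y(a)\neq0$ and $\K(H_C)$ is simple, $E_a$ contains the constant projection onto a summand of level $y$. Each entry of $\rho((a-\e)_+)$ is supported on finitely many summands of levels below $y$. By \eqref{eq:infinitesimal}, a sequence of partial isometries moves these supports under that constant projection. So $\rho((a-\e)_+)\in E_a$, and hence $\rho(a)\in E_a$. If $a\notin A$, then $\pi(a)$ is a nonzero scalar on the summand of level $\top$, and the same argument applies to $\rho(a)$ directly. Thus $\rho\in\mathcal C$.

Given $\dl'>0$, we therefore find $w_1,\dots,w_N\in R$ with
\[
\Big\|\rho(a)-\sum_{i=1}^Nw_i^*\pi(a)w_i\Big\|<\dl'\qquad(a\in F).
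\]
For all large $r$ this remains true with $rw_i$ in place of $w_i$, so we assume that $w_i=rw_i$.

Now let $q$ and $f$ be given. Choose $k$ with $q_k\geq q^{\oplus2N}$. Let $w_{ij}\colon qG_1\to rH_1$, for $1\leq j\leq2N$, be the restriction of the $k$th entry of $w_i$ to the $j$th copy of $qG_1$. Choose matrix units $e_{ij}$ for a unital copy of $M_{2N}(\C)$ in $\QQ$ with $f=\sum_{i\leq N}e_{ii}$, and put
\[
W_0=\sum_{i=1}^N\sum_{j=1}^{2N}w_{ij}\otimes e_{ij}.
\]
Then $W_0=frW_0q$, and for $a\in F$ the operator
\[
W_0^*\pi(a)W_0=\sum_{j,l}\Big(\sum_iw_{ij}^*\pi(a)w_{il}\Big)\otimes e_{jl}
\]
is within $\dl'$ of $q\sigma(a)q$. In particular $\|W_0^*W_0-q\|<\dl'$. If $\dl'$ is small enough in terms of $\dl$, the polar part of $W_0$ is the required $W$.
\end{proof}

From now on, fix a projection $f\in\QQ$ of trace $\frac12$.

\begin{lemma}\label{lem:isometry}
Let $F$, $\dl$ and $r$ be as in Lemma \ref{lem:domination}. There is an isometry $V\in\LL(G,H)$ such that $V-\iota$ is compact, $(1-f)rV=0$, and
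\[
\|\pi(a)V-V\sigma(a)\|\leq4\sqrt\dl\qquad(a\in F).
\]
\end{lemma}

\begin{proof}
Choose a coordinate projection $r'\geq\iota^*r\iota$ on $G$ with $\|(\pi(a)\iota-\iota\sigma(a))(1-r')\|\leq\dl$ for $a\in F$. The convex hull of the coordinate projections above $r'$ contains a quasicentral approximate unit. Take $e$ in this convex hull such that $e^{1/2}$ and $(1-e)^{1/2}$ commute with $\sigma(F)$ up to $\dl$. The operator $T=\iota(1-e)^{1/2}$ satisfies
\[
rT=0,\qquad\|\pi(a)T-T\sigma(a)\|\leq2\dl\quad(a\in F).
\]
Let $q$ be a coordinate projection with $qe=e$. Take $W$ from Lemma \ref{lem:domination} for $q$ and $f$, and put
\[
V=We^{1/2}+T.
\]
Since $W^*T=0$, this is an isometry. Clearly $V-\iota$ is compact and $(1-f)rV=0$.

Let $a\in F$. Then $e^{1/2}W^*\pi(a)We^{1/2}$ is within $2\dl$ of $e\sigma(a)$, and $T^*\pi(a)T$ is within $2\dl$ of $(1-e)\sigma(a)$. Each cross term in $V^*\pi(a)V$ has norm at most $2\dl$. Hence $\|V^*\pi(a)V-\sigma(a)\|\leq8\dl$. As $a$ is unitary, this gives $\|\pi(a)V-V\sigma(a)\|^2\leq16\dl$.
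\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Choose increasing test sets $F_n$ whose union spans a dense subspace of $A^\sim$, and put $\dl_n=4^{-n}$. Choose $r_n$ and $V_n$ for $(F_n,\dl_n)$ by the two lemmas, with $r_n$ increasing to $1$. The projection $P_n=1-V_nV_n^*$ is compact, because $1-\iota\iota^*$ is. It dominates $(1-f)r_n$. Define u.c.p.\ maps
\[
\psi_n\colon A^\sim\to\LL(P_nH)=P_n\K(H)P_n,\qquad\psi_n(a)=P_n\pi(a)P_n.
\]
Their codomains are unital AF algebras. We have
\begin{equation}\label{eq:norm}
\|\psi_n(a)\|\geq\|r_n\pi(a)r_n\|\longrightarrow\|a\|\qquad(a\in A),
\end{equation}
and, since $V_n^*P_n=0$,
\begin{equation}\label{eq:mult}
\|(1-P_n)\pi(a)P_n\|=\|V_n^*\pi(a)P_n\|\leq4\cdot2^{-n}\qquad(a\in F_n).
\end{equation}
Hence $U_n\colon P_nH\oplus G\to H$, $(\xi,\zeta)\mapsto\xi+V_n\zeta$, is an $(F_n,8\cdot2^{-n})$-equivalence from $\psi_n\oplus\sigma$ to $\pi$.

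The unitary $U_{n+1}^*U_n$ is a compact perturbation of $0\oplus1$, because $P_n$, $P_{n+1}$ and $V_{n+1}^*V_n-1$ are compact. By the remark before Lemma \ref{lem:exchange}, there is an $(F_n,17\cdot2^{-n})$-equivalence from $\psi_n\oplus\sigma$ to $\psi_{n+1}\oplus\sigma$ which is the identity on $(1-q)G$, for some coordinate projection $q$. Choose a coordinate projection $q'\geq q$ with $\|(1-q')\sigma(a)q\|\leq\dl_n$ for $a\in F_n$.

Let $m\in\{n,n+1\}$. Apply the property of $r_m$ in Lemma \ref{lem:domination} to $q'$ and $1-f$. The resulting $W$ has range in $(1-f)r_mH\subseteq P_mH$, so $W^*\psi_m(a)W=W^*\pi(a)W$. Lemma \ref{lem:exchange} now gives an $(F_n,25\cdot2^{-n})$-equivalence from $\psi_n\oplus\psi_m$ to $\psi_{n+1}\oplus\psi_m$. Using $m=n$, a flip of the summands, and then $m=n+1$, we obtain an $(F_n,50\cdot2^{-n})$-equivalence from $\psi_n\oplus\psi_n$ to $\psi_{n+1}\oplus\psi_{n+1}$.

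Use these unitaries to identify all the modules $P_nH\oplus P_nH$ with the first. The maps $\psi_n\oplus\psi_n$ then converge pointwise to a u.c.p.\ map $\phi$ from $A^\sim$ into the AF algebra $M_2(P_1\K(H)P_1)$. By \eqref{eq:mult}, $\phi$ sends every element of $\bigcup_nF_n$ to a unitary. These elements therefore lie in the multiplicative domain, and $\phi$ is a $*$-homomorphism. It is isometric on $A$ by \eqref{eq:norm}.
\end{proof}

\begin{remark}
Suppose that $A$ is separable, exact and stably finite, and that no ideal of $A$ has a nonzero trace. Then a tracial filtration of $A\otimes\QQ$ has $N_y=I_y$ for all $y$. Theorem \ref{thm:criterion} applies with $C=\C$ and with $\pi_y=\sigma_y$ any representation with kernel $I_y$. This recovers Gabe's traceless embedding theorem \cite{GabeAF}, without the UCT and without the classification of $\mathcal O_2$-stable algebras.
\end{remark}

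\section{Cuntz pairs with small differences}\label{sec:pairs}

We now convert a filtration into the data required by Theorem \ref{thm:criterion}.

\begin{theorem}\label{thm:pairs}
Let $A$ be a separable exact \Cs-algebra with a tracial filtration $(I_y,\tau_y)_{y\in\Lambda}$ whose traces are amenable. Suppose that $I/N$ satisfies the UCT for all admissible ideals $N\subseteq I$. Then there are a simple unital AF algebra $C$ and Cuntz pairs $(\pi_y,\sigma_y)$ on $H_C$ such that
\[
\ker\pi_y=N_y,\qquad\ker\sigma_y=I_y,\qquad\lim_{y\to\infty}\|\pi_y(a)-\sigma_y(a)\|=0\quad(a\in A).
\]
\end{theorem}

We keep these hypotheses throughout the section. We first construct the pairs, then make them small in $K$-theory, and finally make them small in norm.

\begin{lemma}\label{lem:layers}
There is a simple unital AF algebra $C$, with $\Gamma:=K_0(C)$ a rational vector space, and there are Cuntz pairs $(\pi'_y,\sigma'_y)$ on $H_C$ such that
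\begin{equation}\label{eq:kernels}
\sigma'_y(I_y)=0,\qquad I_y\cap\ker\pi'_y=N_y.
\end{equation}
\end{lemma}

\begin{proof}
If $\tau_y=0$, take $\pi'_y=\sigma'_y=0$. Otherwise $D=I_y/N_y$ carries the faithful trace $\tau_y$, and it satisfies the UCT by Lemma \ref{lem:defect}. Choose positive contractions $h_n\in\Ped(D)$ generating $D$ as an ideal. Choose nonzero orthogonal projections $f_n\in\QQ$ with $\sum_nd_{\tau_y}(h_n)\tr(f_n)<1$. Then $D_0=\her(\sum_n2^{-n}h_n\otimes f_n)$ is full in $D\otimes\QQ$, and $\tau_y\otimes\tr$ has norm less than one on $D_0$. It extends to a faithful amenable tracial state on $D_0^\sim$. By Theorem \ref{thm:sch}, there is a trace-preserving embedding of $D_0^\sim$ into a simple unital monotracial AF algebra $C_y$.

Let $\Gamma\subseteq\R$ be a countable rational subspace containing $1$ and the traces of all projections in all $C_y$. Let $C$ be the unital AF algebra with ordered $K_0$-group $\Gamma$ and $[1]=1$. It is simple, and each $C_y$ embeds unitally into it. Brown's stable isomorphism $D\otimes\QQ\otimes\K\cong D_0\otimes\K$ \cite{LBrown} preserves traces. We thus get $*$-homomorphisms
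\[
\rho_y\colon I_y\to\K(H_C),\qquad\ker\rho_y=N_y,\qquad(\rho_y)_*=(\tau_y)_*.
\]

Restrict $\rho_y$ to the submodule $\overline{\rho_y(I_y)H_C}$, extend it to $A$, and add the zero representation on $H_C$. By Kasparov's stabilization theorem, we may then regard $\rho_y$ as a representation of $A$ on $H_C$. It induces a Busby map $A/I_y\to\LL(H_C)/\K(H_C)$. This map is nuclear by Section \ref{sec:nuclear}, so it has a c.p.\ contractive lift and defines a class in $\mathrm{Ext}^{-1}(A/I_y,C)=KK^1(A/I_y,C)$. Its index map is $(\tau_y)_*\circ\partial=0$. By \eqref{eq:UCT} the class is zero. This means that there are representations $\lambda_y$ and $\sigma'_y$ of $A/I_y$ such that $\pi'_y:=\rho_y\oplus\lambda_y$ agrees with $\sigma'_y$ modulo compact operators \cite[15.6 and 17.6]{Blackadar}.
\end{proof}

Each pair induces a homomorphism $\kappa_y\colon K_0(A/N_y)\to\Gamma$. Fix a countable family of ideals of $A$, closed under finite sums, such that every ideal is generated by the members it contains. List all pairs $(L_i,g_i)$, $i\in\N$, with $L_i$ in this family and $g_i\in K_0(A/L_i)$. When $L_i\subseteq N_y$, we write $\kappa_y(g_i)$ for the value of $\kappa_y$ on the image of $g_i$.

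\begin{lemma}\label{lem:Ksmall}
The pairs in Lemma \ref{lem:layers} can be chosen so that, for each $i$, we have $\kappa_y(g_i)=0$ for all but finitely many $y$ with $L_i\subseteq N_y$.
\end{lemma}

\begin{proof}
Adding a Cuntz pair of representations of $A/I_y$ preserves \eqref{eq:kernels}. By \eqref{eq:UCT}, we may thereby change $\kappa_y$ by any homomorphism that factors through $K_0(A/I_y)$.

Fix $m$. For $y\in\Lambda$ put $T(y)=\{i\leq m\mid L_i\subseteq N_y\}$. The elements $g_i$ define linear maps
\[
\Q^{T(y)}\to K_0(A/N_y)\otimes\Q\qquad\text{and}\qquad\Q^{T(y)}\to K_0(A/I_y)\otimes\Q,
\]
with kernels $Z_y^-\subseteq Z_y^+$. If $x<y$ and $T(x)=T(y)$, then $Z_x^+\subseteq Z_y^-$ by (F1). Counting dimensions, we see that $Z_y^-=Z_y^+$ outside a set $S_m$ of at most $m2^m$ indices. For $y\notin S_m$, the restriction of $\kappa_y$ to the rational span of $\{g_i\mid i\in T(y)\}$ factors through a subspace of $K_0(A/I_y)\otimes\Q$. Extend it linearly and subtract. This makes $\kappa_y(g_i)=0$ for all $i\in T(y)$.

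Enlarge the finite sets $S_m$ so that they increase to $\Lambda$. For $y\in S_{m+1}\setminus S_m$, make the correction that corresponds to $m$.
\end{proof}

Fix pairs as in Lemma \ref{lem:Ksmall}, and let $\omega_y$ be an ample representation of $A/I_y$ on $\ell^2$. We regard $\omega_y\otimes1$ as a representation of $A$ on $\ell^2\otimes H_C$.

\begin{lemma}\label{lem:small}
Let $F$ be a test set and $\eta>0$. For all but finitely many $y$, there is an $(F,\eta)$-equivalence from $\pi'_y\oplus(\omega_y\otimes1)$ to $\sigma'_y\oplus(\omega_y\otimes1)$ which is a compact perturbation of the identity.
\end{lemma}

\begin{proof}
If not, there is a strictly monotone sequence $(y_n)$ of indices for which the conclusion fails. We write $n$ for $y_n$ in subscripts. Let $L=\overline{\bigcup_nI_n}$ if the sequence increases, and $L=\bigcap_nI_n$ if it decreases. By (F1), the same formulas hold with $N_n$ in place of $I_n$. The ideal $L$ is admissible, so $A/L$ satisfies the UCT. In both cases:
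\begin{enumerate}[(a)]
\item $\|\pi'_n(a)\|\to0$ and $\|\sigma'_n(a)\|\to0$ for $a\in L$;
\item each element of $K_0(A/L)$ is the image of some $g_i$ with $L_i\subseteq N_n$ for all large $n$.
\end{enumerate}
For (b), note that the ideals $L_i$ in question form a directed family with dense union in $L$.

Consider the sequence algebra and ideal
\[
\mathcal M=\ell^\infty(\LL(H_C))/c_0(\LL(H_C)),\qquad\mathcal J=\ell^\infty(\K(H_C))/c_0(\K(H_C)).
\]
By (a), the sequences $(\pi'_n)$ and $(\sigma'_n)$ define $*$-homomorphisms $\pi,\sigma\colon A/L\to\mathcal M$ with difference in $\mathcal J$. They are nuclear by Section \ref{sec:nuclear}. Since $\K(H_C)$ is a stable AF algebra, $K_1(\mathcal J)=0$ and $K_0(\mathcal J)=\prod\Gamma/\bigoplus\Gamma$. For $g_i$ as in (b), the pair $(\pi,\sigma)$ sends the image of $g_i$ to the class of $(\kappa_n(g_i))_n$. This class is zero by Lemma \ref{lem:Ksmall}. So the pair induces the zero map $K_0(A/L)\to K_0(\mathcal J)$.

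Choose a separable subalgebra $\mathcal M_0\subseteq\mathcal M$ into which $\pi$ and $\sigma$ are nuclear. By enlarging it countably many times, arrange that $J=\mathcal M_0\cap\mathcal J$ has $K_1(J)=0$, and that $K_0(J)$ is divisible and injects into $K_0(\mathcal J)$. By \eqref{eq:UCT}, the pair has class zero in $KK(A/L,J)$.

Let $\omega$ be an ample representation of $A/L$ on $\ell^2$. Theorem \ref{thm:DE}, followed by a small perturbation, gives an $(F,\eta/3)$-equivalence $u$ from $\pi\oplus(\omega\otimes1)$ to $\sigma\oplus(\omega\otimes1)$ with $u-1\in\LL(\C\oplus\Omega)\otimes J$, where $\Omega\subseteq\ell^2$ is finite dimensional. Let $\Omega'$ be the span of $\omega(F)\Omega$. For $a\in F$, the intertwining error lies in $\LL(\C\oplus\Omega')\otimes J$. It is a finite matrix over $\mathcal J$, so its norm is the upper limit of the norms of any lift. Lift $u$ to a sequence of unitaries $u_n\in1+\LL(\C\oplus\Omega)\otimes\K(H_C)$. For large $n$, the unitary $u_n$ is an $(F,\eta/2)$-equivalence
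\[
\text{from}\quad\pi'_n\oplus(\omega\otimes1)\quad\text{to}\quad\sigma'_n\oplus(\omega\otimes1).
\]

It remains to replace $\omega$ by $\omega_n$. Choose $\dl\in(0,1]$ with $8\sqrt\dl\leq\eta/2$, and let $\theta\colon A^\sim\to\LL(\Omega')$ be the compression of $\omega$. We claim that for large $n$ there is an isometry $w_n\colon\Omega'\to\ell^2$ with
\[
\|w_n^*\omega_n(a)w_n-\theta(a)\|\leq\dl\qquad(a\in F).
\]
By Glimm's lemma in its matrix form, every u.c.p.\ map into $\LL(\Omega')$ is a pointwise limit of isometric compressions of any ample representation of its domain \cite[Sections 1.4 and 1.7]{BO}. In the increasing case $\theta$ factors through $(A/I_n)^\sim$, and the claim follows. In the decreasing case $\bigoplus_j\omega_j$ is ample for $A/L$. So for large $n$, the map $\theta$ is within $\dl/2$ on $F$ of an isometric compression of $\omega_1\oplus\dots\oplus\omega_n$. That compression factors through $(A/I_n)^\sim$, and a second application of Glimm's lemma proves the claim.

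Apply Lemma \ref{lem:exchange} to $u_n$, with $q$ and $q'$ the projections onto $\Omega\otimes H_C$ and $\Omega'\otimes H_C$, with $W=w_n\otimes1$, and with $\chi=\omega_n\otimes1$. The resulting $(F,\eta)$-equivalence is $1+(1\oplus W)(u_n-1)(1\oplus W)^*$, a compact perturbation of the identity. This contradicts the choice of $y_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pairs}]
Put $\sigma_y=\sigma'_y\oplus(\omega_y\otimes1)$. Apply Lemma \ref{lem:small} with $\eta=1/m$ and increasing test sets $F_m$ whose union spans a dense subspace of $A^\sim$. A diagonal choice gives unitaries $u_y$, each a compact perturbation of the identity, such that
\[
\pi_y:=u_y\big(\pi'_y\oplus(\omega_y\otimes1)\big)u_y^*
\]
satisfies $\|\pi_y(a)-\sigma_y(a)\|\to0$ for all $a$. These are Cuntz pairs on a module isomorphic to $H_C$. Their kernels are as stated, by \eqref{eq:kernels} and because $\ker\omega_y=I_y$.
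\end{proof}

\section{AF embeddings}\label{sec:main}

\subsection{The main theorems}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Subalgebras of AF algebras are quasidiagonal. Conversely, let $A$ be quasidiagonal, and take a filtration from Theorem \ref{thm:filtration} (ii). If $N\subseteq I$ are admissible, then $I/N$ is a stably finite subquotient. So Theorem \ref{thm:pairs} applies. Its pairs satisfy condition (i) of Theorem \ref{thm:criterion}. For condition (ii), choose $y$ by (F2). Then $\pi_y(a)\neq0$, and by (F1) we have $(a-\e)_+\in I_y\subseteq I_x=\ker\sigma_x$ for all $x\geq y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nuclear}]
Only sufficiency needs proof, so let $A$ be stably finite. The quotients of $A\otimes\QQ$ are the algebras $(A/I)\otimes\QQ$, so the hypotheses pass to $A\otimes\QQ$. We may thus assume that $A\cong A\otimes\QQ$. Theorem \ref{thm:filtration} (i) gives a tracial filtration, whose traces are amenable by nuclearity. For admissible $N\subseteq I$, the algebra $I/N$ is the kernel of the semisplit surjection $A/N\to A/I$, so it satisfies the UCT. Conclude as in the previous proof.
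\end{proof}

Quotients of type I algebras are type I, and so satisfy the UCT \cite{RS}. This proves Corollary \ref{cor:intro} (i). We also obtain the $K_0$-embedding property of Brown and Dadarlat \cite{BD}, with an AF codomain.

\begin{corollary}
Let $A$ be separable, nuclear and stably finite, with all quotients satisfying the UCT. Let $S\subseteq K_0(A)$ be a subgroup with $S\cap K_0(A)^+=\{0\}$. Then there is an embedding $\phi$ of $A$ into an AF algebra with $\phi_*(S)=0$.
\end{corollary}

\begin{proof}
By the UCT for $C_0(\R\times\N)$, there is an extension
\[
0\to A\otimes\K\to E\to C_0(\R\times\N)\to0
\]
whose index map has range $S$. Every projection $p$ over $E$ lies over the ideal. If its class vanishes in $K_0(E)$, then $[p]\in S\cap K_0(A)^+=\{0\}$, so $p=0$. Thus $E$ is stably finite. Its quotients are extensions of commutative algebras by quotients of $A\otimes\K$, so they satisfy the UCT. Restrict an AF embedding of $E$ to $A$.
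\end{proof}

\subsection{Crossed products}
The ideals of a crossed product by a non-free action are hard to describe. We avoid them by passing to a larger algebra.

\begin{theorem}\label{thm:crossed}
Let a countable amenable group $G$ act on a separable nuclear \Cs-algebra $B$. Suppose either that $B$ is commutative, or that $G$ is torsion-free and all quotients of $B$ satisfy the UCT. Then $B\rtimes G$ embeds into an AF algebra if and only if it is stably finite.
\end{theorem}

\begin{proof}
Let $B\rtimes G$ be stably finite. Choose a free minimal action of $G$ on a compact, metrizable, zero-dimensional space $Y$ \cite{HM}. The algebra $C(Y)\rtimes G$ is simple and nuclear, has a tracial state, and satisfies the UCT \cite{Tu}. By Theorem \ref{thm:sch} it embeds into an AF algebra $D$. The diagonal subgroup of $G\times G$ gives inclusions
\[
B\rtimes G\subseteq A:=(B\otimes C(Y))\rtimes G\subseteq(B\rtimes G)\otimes(C(Y)\rtimes G)\subseteq(B\rtimes G)\otimes D.
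\]
So $A$ is stably finite.

The group $G$ acts freely on the spectrum of $B\otimes C(Y)$. Hence every quotient of $A$ has the form $B'\rtimes G$, for an equivariant quotient $B'$ of $B\otimes C(Y)$ \cite{Sierakowski}. If $B$ is commutative, then $B'\rtimes G$ satisfies the UCT by \cite{Tu}. In the other case, $B'$ is an inductive limit of finite direct sums of quotients of $B$, so it satisfies the UCT. Crossed products by torsion-free amenable groups preserve the UCT, by \cite{HK} and \cite[Corollary 9.4]{MN}. In both cases Theorem \ref{thm:nuclear} applies to $A$.
\end{proof}

This contains Corollary \ref{cor:intro} (ii). It also gives (iii), because a $k$-graph algebra is stably isomorphic to the crossed product of an AF algebra by $\Z^k$ \cite[Theorem 5.5]{KP}. The case of cofinal $2$-graphs was proved in \cite{CaHS}.

\subsection{Actions of $\Z^2$}
In rank two, stable finiteness can be read off from the action.

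\begin{theorem}\label{thm:Z2}
Let $\alpha,\beta$ be commuting automorphisms of an AF algebra $B$, and put
\[
S=(1-\alpha_*)K_0(B)+(1-\beta_*)K_0(B).
\]
Then $B\rtimes\Z^2$ embeds into an AF algebra if and only if $S\cap K_0(B)^+=\{0\}$.
\end{theorem}

\begin{proof}
Let $I$ be an invariant ideal of $B$. Since $K_1(I)=0$, two applications of the Pimsner--Voiculescu sequence give an exact sequence, natural in $I$,
\begin{equation}\label{eq:PV}
0\to K_0(I)_{\Z^2}\to K_0(I\rtimes\Z^2)\to K_0(I)^{\Z^2}\to0.
\end{equation}
Its outer terms are the coinvariants and the invariants. In particular $S$ vanishes in $K_0(B\rtimes\Z^2)$, so the condition is necessary for stable finiteness.

Now assume the condition. By Theorem \ref{thm:crossed}, it suffices to exclude a nonzero projection $p$ over $B\rtimes\Z^2$ with class zero. Such a $p$ is homotopic to its translates under the dual action. The ideal it generates is therefore invariant under that action, and equals $I\rtimes\Z^2$ for an invariant ideal $I$ of $B$. This ideal is compact, so it is also generated by a projection $q\in I$. The map $K_0(I)\to K_0(B)$ is injective, as $B$ is AF. Comparing \eqref{eq:PV} for $I$ and for $B$, we see that the class of $p$ in $K_0(I\rtimes\Z^2)$ is the image of some $x\in K_0(I)\cap S$.

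Order the group $K_0(I)/(K_0(I)\cap S)$ by the image of $K_0(I)^+$. By hypothesis this is a partial order, and $[q]\neq0$ in the quotient. The translates of $q$ generate $I$, so $[q]$ is an order unit. The group therefore has a state \cite{GH}. This state comes from an invariant trace $\tau$ on the AF algebra $I$, with $\tau(q)=1$ and $\tau_*(x)=0$. The dual trace on $I\rtimes\Z^2$ is then nonzero but vanishes on the full projection $p$, which is impossible.
\end{proof}

For commuting homeomorphisms $T_1,T_2$ of the Cantor set $X$, the theorem takes the following form. The algebra $C(X)\rtimes\Z^2$ is AF embeddable exactly when, for all $f_1,f_2\in C(X,\Z)$, the inequality
\[
f_1\circ T_1+f_2\circ T_2\leq f_1+f_2
\]
forces equality.

\end{document}
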